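\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\usepackage{enumitem}
\setlist[enumerate]{label=$(\mathrm{\arabic*})$}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
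\newcommand{\cW}{\mathcal{W}}
\newcommand{\Lbar}{\overline{\mathcal{L}}}
\newcommand{\dbar}{\overline{\delta}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\coLie}{coLie}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Sp}{sp}

\title[The freeness conjecture in positive characteristic]{Multiple polylogarithms and the freeness conjecture in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Goncharov conjectured that the Lie coalgebra of multiple polylogarithms of a field becomes cofree when its weight one part is removed.
We prove this in all weights for every infinite field of positive characteristic, and also for every quadratically closed field.
The proof compares a filtration by the coefficients of multiple Lerch series with the quasi-shuffle algebra.
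We give applications to polylogarithmic complexes and to the depth conjecture.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}
Let $F$ be an infinite field, and let
\[
\cL(F)=\bigoplus_{n\ge 1}\cL_n(F),\qquad \delta\colon \cL(F)\to \Lambda^2\cL(F)
\]
be the Lie coalgebra of formal multiple polylogarithms over $F$, graded by the weight (\cite{CMRR24}, see Theorem~\ref{thm:CMRR}).
It is spanned over $\Q$ by elements which model the series
\[
\Li_{k_1,\ldots,k_r}(b_1,\ldots,b_r)=\sum_{0<m_1<\cdots<m_r}\frac{b_1^{m_1}\cdots b_r^{m_r}}{m_1^{k_1}\cdots m_r^{k_r}}
\]
modulo products, and it is expected to be the Lie coalgebra of mixed Tate motives over $F$.
Its weight one part is $F^{\times}\otimes\Q$. The quotient
\[
\Lbar(F):=\cL(F)/\cL_1(F)
\]
is a Lie coalgebra whose cobracket is denoted by $\dbar$.
For $n\ge 2$, we put
\[
\cP_n(F):=\Ker\left(\dbar\colon \cL_n(F)\to \Lambda^2\Lbar(F)\right).
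\]
This space contains the span $\cB_n(F)$ of the classical polylogarithms $\Li_n(b)$ for $b\in F^\times$.

Goncharov's freeness conjecture says that the elements of weight at least two in the motivic Lie algebra of a field form a free Lie algebra, and it specifies the generators.
For $\cL(F)$, it takes the following form.

\begin{conj}[{cf.~\cite[Sect.~1]{Gon95}}]
\label{conj:Gon}
Let $F$ be an infinite field.
\begin{enumerate}
\item The Lie coalgebra $\Lbar(F)$ is cofree.
\item We have $\cP_n(F)=\cB_n(F)$ for all $n\ge 2$.
\end{enumerate}
\end{conj}

The assertion (1) is equivalent to $H^2(\Lbar(F))=0$.
It is a counterpart of Bogomolov's conjecture on the commutator subgroups of pro-$l$ Galois groups (\cite[Conj.~19]{BT11}, \cite{Pos05}).
The assertion (2) describes $H^1(\Lbar(F))$.
This paper is about (1).
We consider two conditions on $F$:
\begin{itemize}
\item[$(\mathrm{Fr})$] The characteristic of $F$ is a prime $p$.
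\item[$(\mathrm{Rad})$] For some prime $q\neq\ch(F)$, the field $F$ contains a primitive $q$-th root of unity and $F^\times=(F^{\times})^q$.
\end{itemize}
Every quadratically closed field satisfies one of them.

\begin{thm}[{Theorem~\ref{thm:cofree} and Corollary~\ref{cor:complex}}]
\label{thm:main_intro}
Let $F$ be an infinite field satisfying $(\mathrm{Fr})$ or $(\mathrm{Rad})$.
\begin{enumerate}
\item The Lie coalgebra $\Lbar(F)$ is cofree, that is,
\[
\Lbar(F)\simeq \coLie\Big(\bigoplus_{n\ge2}\cP_n(F)\Big).
\]
\item For every $n\ge 2$, the weight $n$ part of the cohomology of $\cL(F)$ is the cohomology of the complex
\begin{equation}
\label{eq:Gamma}
\cP_n(F)\to \cP_{n-1}(F)\otimes F^\times_\Q\to\cdots\to \cP_2(F)\otimes\Lambda^{n-2}F^\times_\Q\to\Lambda^nF^\times_\Q
\end{equation}
placed in degrees $1,\ldots,n$.
\end{enumerate}
\end{thm}

In particular, Conjecture~\ref{conj:Gon} (1) holds for all function fields over finite fields and for all local fields of positive characteristic.
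We do not prove Conjecture~\ref{conj:Gon} (2), and our method does not reach fields such as $\Q(t)$ (see Remark~\ref{rem:limit}).

Earlier work approaches Conjecture~\ref{conj:Gon} through explicit functional equations and the depth filtration $\cD_\bullet$, where the depth of $\Li_{k_1,\ldots,k_r}$ is $r$.
We refer to \cite{Gan16} and \cite{GR18} for weight four, and to \cite{Rud23} and \cite{CRR25} for depth reductions in arbitrary weight.
Putting $\cB(F)=\bigoplus_{n\ge2}\cB_n(F)$, the iterated cobracket gives a map
\begin{equation}
\label{eq:beta}
\beta\colon \gr^{\cD}\Lbar(F)\to\coLie(\cB(F)),
\end{equation}
and the depth conjecture (\cite{Gon01}) predicts that $\beta$ is bijective.
To our knowledge, the result closest to ours is the following theorem of Charlton, Gangl, Radchenko and Rudenko:

\begin{thm}[{\cite{CGRR24}}]
\label{thm:CGRR}
If $F$ is quadratically closed, then $\beta$ is surjective.
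\end{thm}

This implies that the classes of $\Li_m(a)\wedge\Li_n(b)$ vanish in $H^2(\Lbar(F))$.
It gives cofreeness only if one assumes Conjecture~\ref{conj:Gon} (2).
Our proof needs no information on $\cP_n(F)$, and it also extends Theorem~\ref{thm:CGRR} to all infinite fields of positive characteristic (Corollary~\ref{cor:depth}).

We replace the depth filtration by a filtration defined by the coefficients of $t^j$, for $j\ge1$, in the multiple Lerch series
\begin{equation}
\label{eq:Lerch}
\sum_{0<m_1<\cdots<m_r}\frac{b_1^{m_1}\cdots b_r^{m_r}}{(m_1+t)^{k_1}\cdots (m_r+t)^{k_r}}.
\end{equation}
On the graded quotients, the cobracket of these series is deconcatenation, and they satisfy the quasi-shuffle relations.
The Frobenius map has different eigenvalues on different powers of $t$, so that nothing is lost by putting $t=1$.
After a truncation, the associated graded Lie coalgebra is thus a quotient of the indecomposables of the quasi-shuffle algebra.
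The theorems of Hoffman and of Shirshov-Witt finish the proof.
The coefficients of \eqref{eq:Lerch} are, up to sign, the functions $\Li_{j;k_1,\ldots,k_r}$ of \cite{Rud23}.
The idea of separating weights by the distribution relations and a Vandermonde argument appears in \cite{CGRR24}.

\subsection*{Notation}
Vector spaces, their tensor products and their exterior powers are taken over $\Q$.
For an abelian group $A$, we put $A_\Q=A\otimes_\Z\Q$.
The characteristic of a field $F$ is written $\ch(F)$.
Inside a sequence, $0^j$ stands for $j$ consecutive zeros.

\section{Multiple polylogarithms}
\label{sec:MPL}
This section collects the definitions and the known results on which the proof relies.

\subsection*{Cofree Lie coalgebras}
A \textbf{graded Lie coalgebra} is a vector space $\cN=\bigoplus_{n\ge1}\cN_n$ with a graded map $\delta\colon\cN\to\Lambda^2\cN$ whose extension to an odd derivation of $\Lambda^\bullet\cN$ has square zero.
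The cohomology of the complex $\Lambda^\bullet\cN$ is denoted by $H^i(\cN)$, so that $H^1(\cN)=\Ker(\delta)$.

For a positively graded vector space $V$, let $\coLie(V)=\bigoplus_{r\ge1}\coLie_r(V)$ be the space of indecomposables of the shuffle algebra $\bigoplus_{r\ge0}V^{\otimes r}$, with the cobracket induced by deconcatenation.
We have $H^1(\coLie(V))=V$, and every graded linear map $\cN\to V$ lifts uniquely to a morphism $\cN\to\coLie(V)$.
We say that $\cN$ is \textbf{cofree} if it is isomorphic to some $\coLie(V)$.

\begin{lem}
\label{lem:cofree}
For a graded Lie coalgebra $\cN$, the following are equivalent:
\begin{enumerate}[label=$(\mathrm{\alph*})$]
\item $\cN$ is cofree.
\item $\cN$ is a graded quotient of a cofree Lie coalgebra.
\item $H^i(\cN)=0$ for all $i\ge2$.
\item $H^2(\cN)=0$.
\end{enumerate}
In this case, any graded projection $\cN\to H^1(\cN)$ induces $\cN\xrightarrow{\simeq}\coLie(H^1(\cN))$.
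\end{lem}
\begin{proof}
The implications (a) $\Rightarrow$ (b) and (c) $\Rightarrow$ (d) are trivial.
Suppose that $\cN$ is a graded quotient of $\coLie(V)$.
It is the filtered union of the images $\cN'$ of $\coLie(V')$, where $V'$ runs through the finite-dimensional graded subspaces of $V$.
Each $\cN'$ is finite-dimensional in every degree, and its graded dual is a subalgebra of a free Lie algebra.
This subalgebra is free by the Shirshov-Witt theorem (\cite[Thm.~2.5]{Reu93}), and hence $H^i(\cN')=0$ for $i\ge2$.
Passing to the union, we obtain (c).

Assume (d), and let $f\colon\cN\to\cN'':=\coLie(H^1(\cN))$ be induced by a graded projection.
In each degree $n$, we have an exact sequence
\[
0\to H^1(\cN)_n\to\cN_n\xrightarrow{\delta}\Ker\left((\Lambda^2\cN)_n\to(\Lambda^3\cN)_n\right)\to0,
\]
and the same holds for $\cN''$ by (b) $\Rightarrow$ (c).
The map $f$ is the identity on the left term, and the right term involves only the components of degree less than $n$.
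By induction on $n$, the map $f$ is bijective.
\end{proof}

\subsection*{Correlators}
The Lie coalgebra $\cL(F)$ is defined in \cite{CMRR24} by induction on the weight, following Goncharov's definition of the higher Bloch groups.
Its generators are the \textbf{correlators} below, and its relations are those in (1), together with the ones imposed by (3).
We use nothing about it beyond this theorem.

\begin{thm}[{\cite{CMRR24}}]
\label{thm:CMRR}
The assignment $F\mapsto\cL(F)$ is a functor from infinite fields to graded Lie coalgebras with the following properties.
\begin{enumerate}
\item The space $\cL_n(F)$ is spanned by elements $\Cor(z_0,\ldots,z_n)$ for $z_i\in F$, which are functorial in $F$ and invariant under cyclic permutations.
We have $\cL_1(F)=F^\times_\Q$, where $\Cor(z_0,z_1)$ is the class of $z_1-z_0$ if $z_0\neq z_1$ and is zero otherwise.
For $n\ge2$, the correlators are invariant under the maps $z\mapsto az+c$ with $a\in F^\times$ and $c\in F$, and $\Cor(z,0,\ldots,0)=0$ for all $z\in F$.
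With indices taken modulo $n+1$, we have
\[
\delta\Cor(z_0,\ldots,z_n)=\sum_{s=0}^n\sum_{i=1}^{n-1}\Cor(z_s,z_{s+1},\ldots,z_{s+i})\wedge\Cor(z_s,z_{s+i+1},\ldots,z_{s+n}).
\]
\item For $c\in F$, there is a morphism $\Sp_c\colon\cL(F(x))\to\cL(F)$ of graded Lie coalgebras.
If $z_0,\ldots,z_n\in F(x)$ are regular at $c$ and their values at $c$ are not all equal, then
\[
\Sp_c\Cor(z_0,\ldots,z_n)=\Cor(z_0(c),\ldots,z_n(c)).
\]
\item If $n\ge2$ and $\xi\in\cL_n(F(x))$ satisfies $\delta\xi=0$, then $\Sp_c(\xi)$ does not depend on $c\in F$.
\end{enumerate}
\end{thm}

The \textbf{iterated integrals} are defined by
\begin{equation}
\label{eq:defI}
I(z_0;z_1,\ldots,z_n;z_{n+1}):=\Cor(z_1,\ldots,z_{n+1})-\Cor(z_0,\ldots,z_n)\in\cL_n(F).
\end{equation}
For any non-empty sequence $\ba$ in $F$, the cyclic invariance gives
\begin{equation}
\label{eq:path}
I(z;\ba;z)=0,\qquad I(z;\ba;z')=I(c;\ba;z')-I(c;\ba;z).
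\end{equation}
Substituting \eqref{eq:defI} in the formula for $\delta$, one obtains Goncharov's formula (cf.~\cite{Gon05})
\begin{multline}
\label{eq:deltaI}
\delta I(z_0;z_1,\ldots,z_n;z_{n+1})\\
=\sum_{\substack{0\le s<m\le n\\(s,m)\neq(0,n)}}I(z_0;z_1,\ldots,z_s,z_{m+1},\ldots,z_n;z_{n+1})\wedge I(z_s;z_{s+1},\ldots,z_m;z_{m+1}).
\end{multline}
Its terms are indexed by the non-empty proper blocks $(z_{s+1},\ldots,z_m)$ of $(z_1,\ldots,z_n)$.

For $n\ge2$, the iterated integrals span $\cL_n(F)$.
Indeed, replacing one entry of a correlator by $0$ changes it by an iterated integral, and $\Cor(0,\ldots,0)=0$.

\subsection*{Quasi-shuffle algebra}
Let $\cW$ be the vector space which has as a basis the \textbf{words}
\[
w=[k_1,b_1]\cdots[k_r,b_r]\qquad(r\ge0,\ k_i\in\Z_{\ge1},\ b_i\in F^\times).
\]
We call $r$ the \textbf{depth} of $w$, the elements $b_i$ its \textbf{arguments}, and $|w|:=k_1+\cdots+k_r$ its \textbf{degree}.
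The degree gives a grading $\cW=\bigoplus_{d\ge0}\cW_d$.
The \textbf{quasi-shuffle product} $*$ has the empty word as its unit, and is defined recursively by
\[
(\alpha u)*(\alpha'v)=\alpha(u*\alpha'v)+\alpha'(\alpha u*v)+[k+k',bb'](u*v)
\]
for letters $\alpha=[k,b]$, $\alpha'=[k',b']$ and words $u,v$.

\begin{thm}[{\cite{Hof00}, see also \cite{HI17}}]
\label{thm:Hof}
With the product $*$ and the deconcatenation coproduct, $\cW$ is a graded Hopf algebra isomorphic to the shuffle algebra on the same letters.
In particular,
\[
\cQ:=\cW_{>0}/(\cW_{>0}*\cW_{>0}),\qquad \delta w=\sum_{\substack{w=w'w''\\ w',w''\neq\emptyset}}w''\wedge w'
\]
is a cofree Lie coalgebra.
\end{thm}

For a non-empty word $w=[k_1,b_1]\cdots[k_r,b_r]$, put
\[
\ba(w):=(c_1,0^{k_1-1},\ldots,c_r,0^{k_r-1}),\qquad c_i=(b_ib_{i+1}\cdots b_r)^{-1}.
\]
This is a bijection from the words of degree $d\ge 1$ to the sequences in $F$ of length $d$ whose first entry is not zero.
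The arguments are recovered as $b_i=c_{i+1}/c_i$, where $c_{r+1}=1$.

\begin{dfn}
For $j\ge0$ and a word $w$ of depth $r\ge1$, we define
\[
L_j(w):=(-1)^rI(0;0^j,\ba(w);1)\in\cL_{|w|+j}(F),
\]
and extend $L_j$ linearly to $\cW_{>0}$.
\end{dfn}

The element $L_j(w)$ models the coefficient of $t^j$ in \eqref{eq:Lerch}.
In particular, $L_0(w)$ is the multiple polylogarithm $\Li_{k_1,\ldots,k_r}(b_1,\ldots,b_r)$.

\section{Functional equations}
\label{sec:FE}
Let $F$ be an infinite field.
We need some familiar identities among multiple polylogarithms.
Since we use them in any characteristic and for arbitrary arguments, we derive them here from their complex versions.

\subsection*{Symbols}
For a graded Lie coalgebra $\cN$, we regard $\Lambda^2\cN$ as a subspace of $\cN\otimes\cN$ by $a\wedge b=a\otimes b-b\otimes a$.
Iterating the component $\cN_n\to\cN_{n-1}\otimes\cN_1$ of $\delta$, we obtain the \textbf{symbol}
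\[
S\colon\cN_n\to\cN_1^{\otimes n}.
\]

Let $K=F(x_1,\ldots,x_s)$ be a rational function field.
A sequence in $K$ is said to be \textbf{generic} if its non-zero entries are $F^\times$-multiples of pairwise distinct Laurent monomials in $x_1,\ldots,x_s$.
Let $\cM^{(s)}\subset\cL(K)$ be the span of the correlators of generic sequences.
It is a Lie subcoalgebra by Theorem~\ref{thm:CMRR} (1).

\begin{lem}
\label{lem:symbol}
The symbol is injective on $\cM^{(s)}_n$ for every $n\ge 2$.
\end{lem}
\begin{proof}
First, we show that any $\xi\in\cL_n(E(x))$ with $\delta\xi=0$ is the image of $\Sp_0(\xi)\in\cL_n(E)$, where $E$ is an infinite field.
Put $E'=E(x)$, and let $\xi'\in\cL_n(E'(y))$ be the image of $\xi$ under the $E$-embedding $x\mapsto y$.
By the affine invariance, we can write $\xi$ in terms of correlators whose entries are regular at $0$, with values not all equal.
Theorem~\ref{thm:CMRR} (2) then shows that $\Sp_x(\xi')=\xi$ and that $\Sp_0(\xi')$ is the image of $\Sp_0(\xi)$.
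These two elements agree by Theorem~\ref{thm:CMRR} (3).

Next, we prove that $\delta$ is injective on $\cM_n^{(s)}$ by induction on $s$.
For $s=0$, a generic sequence has at most one non-zero entry, so that $\cM_n^{(0)}=0$.
Let $s\ge1$, and take a generic sequence which is not identically zero.
Divide it by $x_s^e$, where $e$ is the least exponent of $x_s$ in its non-zero entries, and put $x_s=0$.
The result is a generic sequence with a non-zero entry, and thus its entries are not all equal.
Hence the specialization at $x_s=0$ maps $\cM_n^{(s)}$ to $\cM_n^{(s-1)}$.
If $\xi\in\cM_n^{(s)}$ satisfies $\delta\xi=0$, then its specialization vanishes by induction, and $\xi=0$ by the first step.

Finally, any element of $\cM_n^{(s)}$ lies in a finite-dimensional graded Lie subcoalgebra of $\cM^{(s)}$, spanned by the correlators of the subsequences of finitely many generic sequences.
By the second step, the dual Lie algebra $\mathfrak{m}$ is generated by $\mathfrak{m}_1$.
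Therefore, the left-normed bracket $\mathfrak{m}_1^{\otimes n}\to\mathfrak{m}_n$ is surjective, and its transpose $S$ is injective.
\end{proof}

\subsection*{Relations}
Let $\partial$ be the derivation of $\cW$ with respect to concatenation given by
\[
\partial[k,b]=-k\,[k+1,b].
\]
It is a derivation for the operation $([k,b],[k',b'])\mapsto[k+k',bb']$ on letters, and hence also for the product $*$.
For a word $w$ and an integer $m\ge1$, we denote by $w^{(m)}$ the word obtained by raising each argument to the $m$-th power.

\begin{prop}
\label{prop:rel}
Let $u,v,w$ be non-empty words, $r$ the depth of $w$, and $j\ge1$.
\begin{enumerate}
\item We have $L_j(w)=\frac{1}{j!}L_0(\partial^jw)$.
\item We have $L_j(u*v)=0$.
\item If $F$ contains a primitive $q$-th root of unity for a prime $q$, then
\[
L_j(w^{(q)})=q^{j+|w|-r}\sum_{\widetilde{w}}L_j(\widetilde{w}),
\]
where $\widetilde{w}$ runs through the $q^r$ words with $\widetilde{w}^{(q)}=w^{(q)}$.
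\item If $\ch(F)=p>0$, then $L_j(w^{(p)})=p^{j+|w|}L_j(w)$.
\end{enumerate}
\end{prop}

The complex versions are due to Goncharov.
Let $\cL^{\cH}$ be the Lie coalgebra of framed rational Hodge-Tate structures, so that $\cL^{\cH}_1=\C^\times_\Q$.

\begin{thm}[{\cite{Gon01}, \cite{Gon02}, \cite{Gon05}}]
\label{thm:Hodge}
The iterated integrals on the complex line define elements $I^{\cH}(z_0;z_1,\ldots,z_n;z_{n+1})\in\cL_n^{\cH}$ for $z_i\in\C$.
They are given by \eqref{eq:defI} in weight one and satisfy \eqref{eq:deltaI}.
Define $L_j^{\cH}$ from $I^{\cH}$ as above.
If the arguments of $w$ are algebraically independent over $\Q$, and so are those of $u$ and $v$ taken together, then we have
\begin{align*}
jL_j^{\cH}(w)&=L_{j-1}^{\cH}(\partial w)\quad (j\ge1) &&\text{$($shuffle$)$},\\
L_0^{\cH}(u*v)&=0 &&\text{$($quasi-shuffle$)$},\\
L_0^{\cH}(w^{(q)})&=q^{|w|-r}\textstyle\sum_{\widetilde{w}}L_0^{\cH}(\widetilde{w}) &&\text{$($distribution$)$}.
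\end{align*}
\end{thm}

Here, the first relation expresses that the shuffle product of $(0)$ and $(0^{j-1},\ba(w))$ vanishes modulo products.

\begin{proof}[Proof of Proposition~\ref{prop:rel}]
For algebraically independent complex arguments, the identities (1), (2) and (3) hold in $\cL^{\cH}$.
In fact, (1) follows by iterating the shuffle relation.
It reduces (2) and (3) to the case $j=0$, because $\partial$ is a derivation for $*$ which keeps the arguments and raises the degree by one.

Next, we prove the proposition over $K=F(x_1,\ldots,x_s)$, when the arguments of $w$, or those of $u$ and $v$, are the variables $x_1,\ldots,x_s$.
Each iterated integral in the identities has a generic sequence of entries, the end points included.
By Lemma~\ref{lem:symbol}, it is enough to compare the symbols of both sides.

For (4), the Frobenius endomorphism of $K$ sends $L_j(w)$ to $L_j(w^{(p)})$.
It acts on $\cL_1(K)$ by $p$, and hence multiplies the symbols of weight $n$ by $p^n$.

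For the other identities, put $R=\Z[\zeta][x_1^{\pm1},\ldots,x_s^{\pm1}]$, where $\zeta$ is a primitive $q$-th root of unity in (3) and $\zeta=1$ otherwise.
Choose an embedding $R\hookrightarrow\C$ and a homomorphism $R\to K$ which fixes the $x_i$ and preserves the order of $\zeta$.
All the entries come from $R$.
A non-zero difference of two entries of the same sequence has the form $\pm\zeta^aM$ or $\zeta^aM-\zeta^{a'}M'$ with distinct monomials $M,M'$, so that its image in $K$ is not zero.
Let $\Gamma\subset\C^\times$ be the subgroup generated by these differences.
The map $R\to K$ induces a homomorphism $\Gamma\to K^\times$.
Computing with \eqref{eq:deltaI} and the formula in weight one, we see that the symbol of the difference of the two sides is the image of one and the same element of $\Gamma_\Q^{\otimes n}$, both in $\cL^{\cH}$ and in $\cL(K)$.
This element is zero, since $\Gamma_\Q^{\otimes n}\to(\C^\times_\Q)^{\otimes n}$ is injective.

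Finally, we specialize $x_s,\ldots,x_1$ successively to the given arguments in $F^\times$.
As $j\ge1$, every word in $\partial^jw$ has a letter $[k,b]$ with $k\ge2$.
It follows that each correlator in our identities has an entry equal to $0$ and an entry which is a non-zero multiple of a monomial.
This remains true after each specialization.
By Theorem~\ref{thm:CMRR} (2), the specializations are given by substituting the values, and the assertion follows.
\end{proof}

\section{Lerch filtration}
\label{sec:Lerch}
Let $F$ be an infinite field and $\Lbar=\Lbar(F)$.
From now on, $I$ and $L_j$ denote the classes in $\Lbar$.
Since weight one has been removed, the iterated integrals are invariant under affine maps in all weights, and
\begin{equation}
\label{eq:zeros}
I(0;0^i;c)=0\qquad(i\ge1,\ c\in F).
\end{equation}

\subsection*{The filtration and the cobracket}
\begin{dfn}
For $d\ge0$, we define $\Fil_d\subset\Lbar$ to be the span of the elements $L_j(w)$ with $j\ge1$ and $1\le|w|\le d$.
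We call $\Fil_\bullet$ the \textbf{Lerch filtration}.
\end{dfn}

Each $\Fil_d$ is graded by the weight, and $\Fil_0=0$.
The elements $L_0(w)$ are left out of the definition, and the next lemma shows that $L_0(w)$ lies already in $\Fil_{|w|-1}$.
Its proof is the usual argument by which a multiple polylogarithm of weight $n$ is reduced to depth $n-1$.

\begin{lem}
\label{lem:drop}
For every $n\ge1$, we have $\Lbar_n\subset\Fil_{n-1}$.
\end{lem}
\begin{proof}
As $\Lbar_1=0$, we may assume $n\ge2$.
By \eqref{eq:path}, the space $\Lbar_n$ is spanned by the elements $I(z_1;z_1,\ldots,z_n;c)$ with $c\neq z_1$.
After an affine transformation, we have $z_1=0$ and $c=1$.
If all the $z_i$ are zero, then the element vanishes by \eqref{eq:zeros}.
Otherwise, $(z_1,\ldots,z_n)=(0^j,\ba(w))$ for some $j\ge1$ and a word $w$ of degree $n-j$.
The element is then $\pm L_j(w)\in\Fil_{n-1}$.
\end{proof}

\begin{prop}
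\label{prop:cobracket}
For $j\ge1$ and a word $w$ of degree $d\ge1$, we have
\[
\dbar L_j(w)\equiv\sum_{\substack{w=w'w''\\ w',w''\neq\emptyset}}\ \sum_{i=1}^{j-1}L_{j-i}(w'')\wedge L_i(w')\quad\mod\sum_{e+e'=d-1}\Fil_e\wedge\Fil_{e'}.
\]
\end{prop}
\begin{proof}
Write $\ba(w)=(a_1,\ldots,a_d)$ and $a_{d+1}=1$, and let $r$ be the depth of $w$.
We apply \eqref{eq:deltaI} to $L_j(w)=(-1)^rI(0;0^j,a_1,\ldots,a_d;1)$.
There are three kinds of blocks.

\smallskip
\noindent
(a) \emph{The block lies to the left of $a_1$.}
The second factor has the form \eqref{eq:zeros}, and the term vanishes.

\smallskip
\noindent
(b) \emph{The block lies to the right of $a_1$.}
Let $e$ be its length.
The second factor has weight $e$, so that it belongs to $\Fil_{e-1}$ by Lemma~\ref{lem:drop}.
The sequence in the first factor still begins with $(0^j,a_1)$.
Hence the first factor is $\pm L_j(v)$ for a word $v$ of degree $d-e$, and the term lies in $\Fil_{d-e}\wedge\Fil_{e-1}$.

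\smallskip
\noindent
(c) \emph{The block contains $a_1$.}
It is $(0^i,a_1,\ldots,a_m)$ with $0\le i\le j$ and $1\le m\le d$, and the entry before it is $0$.
The term is
\[
(-1)^rI(0;0^{j-i},a_{m+1},\ldots,a_d;1)\wedge I(0;0^i,a_1,\ldots,a_m;a_{m+1}).
\]
If $m=d$, then $i<j$ and the first factor vanishes by \eqref{eq:zeros}.
If $a_{m+1}=0$, then the second factor vanishes by \eqref{eq:path}.
The remaining values of $m$ correspond to the decompositions $w=w'w''$ into non-empty words with $|w'|=m$, and we have
\[
\ba(w')=(a_1/a_{m+1},\ldots,a_m/a_{m+1}),\qquad\ba(w'')=(a_{m+1},\ldots,a_d).
\]
The depths of $w'$ and $w''$ add up to $r$, so that the term is $L_{j-i}(w'')\wedge L_i(w')$.
By Lemma~\ref{lem:drop}, we have $L_0(w')\in\Fil_{m-1}$ and $L_0(w'')\in\Fil_{d-m-1}$.
Therefore, the terms with $i=0$ or $i=j$ can be omitted from the congruence.
\end{proof}

By Proposition~\ref{prop:cobracket}, the cobracket respects the Lerch filtration.
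We obtain a bigraded Lie coalgebra
\[
\cG:=\gr^{\Fil}\Lbar=\bigoplus_{d,j\ge1}\cG_{d,j},
\]
where $\cG_{d,j}$ is the part of weight $d+j$ in $\Fil_d/\Fil_{d-1}$.
By Proposition~\ref{prop:rel} (2), the map $L_j$ induces a surjection
\[
\lambda_j\colon\cQ_d\twoheadrightarrow\cG_{d,j}
\]
for all $d,j\ge1$.
In $\Lambda^2\cG$, we have the equality
\begin{equation}
\label{eq:lambda}
\delta\lambda_j(w)=\sum_{\substack{w=w'w''\\ w',w''\neq\emptyset}}\ \sum_{\substack{j'+j''=j\\ j',j''\ge1}}\lambda_{j''}(w'')\wedge\lambda_{j'}(w').
\end{equation}

\subsection*{Separation of weights}
The conditions on the field enter only through the following lemma.

\begin{lem}
\label{lem:separate}
Suppose that $F$ satisfies $(\mathrm{Fr})$ or $(\mathrm{Rad})$.
For all $d,m\ge1$, the map
\[
(\lambda_1,\ldots,\lambda_m)\colon\cQ_d\to\bigoplus_{j=1}^m\cG_{d,j}
\]
is surjective.
\end{lem}
\begin{proof}
We regard $\lambda_j$ as a map on $\cW_d$, and define an endomorphism $\Phi$ of $\cW_d$ and a number $\theta\in\Q$ as follows.
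Under $(\mathrm{Fr})$, put
\[
\Phi(w)=p^{-d}w^{(p)},\qquad\theta=p.
\]
Under $(\mathrm{Rad})$, a word $w$ of depth $r$ is equal to $v^{(q)}$ for exactly $q^r$ words $v$, and we put
\[
\Phi(w)=q^{d-r}\sum_{v^{(q)}=w}v,\qquad\theta=q^{-1}.
\]
By Proposition~\ref{prop:rel} (4) and (3) respectively, we have $\lambda_j\circ\Phi=\theta^j\lambda_j$ for all $j\ge1$.
The numbers $\theta,\ldots,\theta^m$ are distinct.
For $1\le i\le m$, take a polynomial $f_i$ over $\Q$ whose value is $1$ at $\theta^i$ and $0$ at the others.
Then $f_i(\Phi)(w)$ is mapped to $\lambda_i(w)$ in the $i$-th summand and to zero in the other summands.
Since each $\lambda_i$ is surjective, the assertion follows.
\end{proof}

\begin{ex}
By Proposition~\ref{prop:rel} (1), we have $L_j([1,b])=(-1)^j\Li_{j+1}(b)$, and hence $\Fil_1=\cB(F)$.
For $n\ge4$, Proposition~\ref{prop:cobracket} gives
\[
\dbar L_{n-2}([1,a][1,b])=(-1)^n\sum_{k=2}^{n-2}\Li_{n-k}(b)\wedge\Li_k(a).
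\]
In characteristic $p$, replacing $a$ by $a^{p^e}$ multiplies the $k$-th term by $p^{ek}$.
Letting $e$ vary, we see that each term is a coboundary.
\end{ex}

\section{Cofreeness}
\label{sec:cofree}
In this section, $F$ is an infinite field satisfying $(\mathrm{Fr})$ or $(\mathrm{Rad})$.

\subsection*{The main theorem}
\begin{thm}
\label{thm:cofree}
We have $H^i(\cG)=0$ and $H^i(\Lbar(F))=0$ for all $i\ge2$.
In particular, there is an isomorphism of graded Lie coalgebras
\[
\Lbar(F)\xrightarrow{\simeq}\coLie\Big(\bigoplus_{n\ge2}\cP_n(F)\Big).
\]
\end{thm}
\begin{proof}
Fix $N\ge1$, and let $J\subset\cG$ be the sum of the $\cG_{d,j}$ with $j>Nd$.
If $j'+j''>N(d'+d'')$, then $j'>Nd'$ or $j''>Nd''$.
Thus $\delta J\subset J\wedge\cG$, and
\[
\cG/J=\bigoplus_{d\ge1}\bigoplus_{j=1}^{Nd}\cG_{d,j}
\]
is a Lie coalgebra.
For each word $w$, only finitely many of the $\lambda_j(w)$ are non-zero in $\cG/J$.
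We can therefore define
\[
\lambda:=\sum_{j\ge1}\lambda_j\colon\cQ\to\cG/J.
\]
Summing \eqref{eq:lambda} over $j$, we obtain
\[
\delta\lambda(w)=\sum_{\substack{w=w'w''\\ w',w''\neq\emptyset}}\lambda(w'')\wedge\lambda(w').
\]
Hence $\lambda$ is a morphism of graded Lie coalgebras, where $\cG/J$ is graded by $d$ and not by the weight.
It is surjective by Lemma~\ref{lem:separate}.
As $\cQ$ is cofree (Theorem~\ref{thm:Hof}), Lemma~\ref{lem:cofree} gives $H^i(\cG/J)=0$ for $i\ge2$.

The space $J$ is concentrated in weights greater than $N$.
The complexes $\Lambda^\bullet\cG$ and $\Lambda^\bullet(\cG/J)$ are thus equal in weights at most $N$.
Since $N$ is arbitrary, we have $H^i(\cG)=0$ for $i\ge2$.

The Lerch filtration induces a filtration on the complex $\Lambda^\bullet\Lbar(F)$ with associated graded complex $\Lambda^\bullet\cG$.
By Lemma~\ref{lem:drop}, it is finite and exhaustive in each weight.
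This implies $H^i(\Lbar(F))=0$ for $i\ge2$.
The last assertion follows from Lemma~\ref{lem:cofree}.
\end{proof}

The theorem passes to every realization of multiple polylogarithms, whether or not the realization is injective.

\begin{cor}
\label{cor:real}
For any graded quotient Lie coalgebra $\cN$ of $\cL(F)$, the Lie coalgebra $\cN/\cN_1$ is cofree.
\end{cor}
\begin{proof}
It is a graded quotient of $\Lbar(F)$, and Lemma~\ref{lem:cofree} applies.
\end{proof}

For instance, one can take for $\cN$ the image of the Hodge realization $\cL(\C)\to\cL^{\cH}$ of \cite{CMRR24}, or the image of the morphism $\cL(F)\to\coLie(F^\times_\Q)$ induced by the projection to weight one.

\subsection*{Polylogarithmic complexes}
\begin{cor}
\label{cor:complex}
For every $n\ge2$, the sequence \eqref{eq:Gamma} is a subcomplex of the weight $n$ part of $\Lambda^\bullet\cL(F)$, and the inclusion is a quasi-isomorphism.
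\end{cor}
\begin{proof}
For $m\ge3$ and $\xi\in\cP_m(F)$, we can write $\delta\xi=\sum_i\xi_i\wedge a_i$ with $\xi_i\in\cL_{m-1}(F)$ and linearly independent $a_i\in F^\times_\Q$.
The component of $\delta^2\xi=0$ with exactly one factor of weight one is $\sum_i\dbar\xi_i\otimes a_i$.
Hence $\xi_i\in\cP_{m-1}(F)$.
Together with $\delta\cP_2(F)\subset\Lambda^2F^\times_\Q$, this shows that \eqref{eq:Gamma} is a subcomplex.

We filter both complexes by the number of factors of weight one.
On the graded quotients, the inclusion becomes the weight $n$ part of
\[
\left(\Q\oplus H^1(\Lbar(F))[-1]\right)\otimes\Lambda^\bullet F^\times_\Q\to\Lambda^\bullet\Lbar(F)\otimes\Lambda^\bullet F^\times_\Q,
\]
where $\Lambda^\bullet F^\times_\Q$ has zero differential.
This is a quasi-isomorphism by Theorem~\ref{thm:cofree}.
\end{proof}

\subsection*{The depth conjecture}
Let $\cD_r\subset\Lbar(F)$ be the span of the $L_0(w)$ for the non-empty words $w$ of depth at most $r$.
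By \eqref{eq:path}, \eqref{eq:zeros} and Proposition~\ref{prop:rel} (1), it contains $I(z;\ba;z')$ whenever $\ba$ has at most $r$ non-zero entries.
It follows that
\[
\Fil_r\subset\cD_r,\qquad\Fil_1=\cD_1=\cB(F),
\]
and \eqref{eq:deltaI} shows that $\dbar$ respects $\cD_\bullet$.
The map $\beta$ in \eqref{eq:beta} is the morphism induced by the projection of $\gr^{\cD}\Lbar(F)$ onto its part of depth one.

\begin{cor}
\label{cor:depth}
\begin{enumerate}
\item The map $\beta\colon\gr^{\cD}\Lbar(F)\to\coLie(\cB(F))$ is surjective.
\item It is bijective if and only if $\cP_n(F)=\cB_n(F)$ for all $n\ge2$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) We grade $\cG$ by $d$.
By Theorem~\ref{thm:cofree} and Lemma~\ref{lem:cofree}, we have $\cG\simeq\coLie(V)$ with $V_1=\cB(F)$.
The composition
\[
\cG\to\gr^{\cD}\Lbar(F)\xrightarrow{\beta}\coLie(\cB(F))
\]
is induced by the projection $V\to V_1$, and is therefore surjective.

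\smallskip
\noindent
(2) If $\beta$ is bijective, then the cobracket is injective on $\cD_r/\cD_{r-1}$ for $r\ge2$, and hence $\Ker(\dbar)=\cD_1$.
Conversely, assume $\Ker(\dbar)=\cB(F)$.
By Theorem~\ref{thm:cofree} and Lemma~\ref{lem:cofree}, a graded projection onto $\cB(F)$ induces an isomorphism $f\colon\Lbar(F)\to\coLie(\cB(F))$.
The $r$-fold iterated cobracket vanishes on $\cD_r$, so that
\[
f(\cD_r)\subset\bigoplus_{s\le r}\coLie_s(\cB(F)),
\]
and $f$ induces $\beta$ on the graded quotients.
By (1) and induction on $r$, these inclusions are equalities.
Thus $\beta$ is bijective.
\end{proof}

\begin{rem}
\label{rem:limit}
\begin{enumerate}
\item The results of this section hold for any infinite field for which the maps in Lemma~\ref{lem:separate} are surjective.
We do not know whether this is the case for $\Q(t)$ or $\C(t)$.
\item The proof of Lemma~\ref{lem:separate} divides by the differences $\theta^i-\theta^j$.
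For this reason, it does not give a statement modulo a fixed prime $l$ in all weights, and it does not prove Bogomolov's conjecture.
\end{enumerate}
\end{rem}

\end{document}
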